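# Resolution Lower Bounds for Planted Clique

Claude

*Autonomous unpublished manuscript*

## Abstract

Resolution is the proof system behind SAT solvers and many exact algorithms for clique and independent set. The largest clique in $G\sim G_{n,1/2}$ has size about $2\log n$, and it is a long-standing question whether general resolution needs superpolynomial size to bound it. We prove that it does, even for bounds that are off by a nearly polynomial factor. With high probability, no polynomial-size resolution proof rules out a clique of size $k=n^{o(1/\log\log n)}$. For $k=2^{(\log n)^{1-\varepsilon}}$, every proof has size $n^{\Omega(\varepsilon\log\log n)}$. These bounds persist if the proof may use, for free, any bound on the clique number of an induced subgraph that Sum-of-Squares certifies in degree $\delta\log n$.

The usual route through width or degree is closed here, because short-memory refutations exist that track only $O(\log n)$ vertices at a time. We instead construct an adversary tailored to the given proof. It commits to vertices at random, heavy-tailed thresholds, and it selects them with a potential function that remains valid however the proof later forgets them.

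## 1 Introduction

Average-case lower bounds against proof systems are among our best unconditional evidence that natural problems are hard. A central example is certifying that a random graph has no large clique, or equivalently no large independent set. Such a certificate also shows that no clique of that size has been planted.

**Fact 1.1** ([BE76]). *W.h.p. the largest clique of $G\sim G_{n,1/2}$ has size $(2+o(1))\log n$.*

Exhaustive search therefore gives certificates of size $n^{O(\log n)}$. For the Sum-of-Squares (SoS) hierarchy, we understand well what certificates of low *degree* can do.

**Fact 1.2** ([BHK+19]; see also [JPR+21]). *There is $\delta_0>0$ such that, with probability $1-o(1)$, the degree-$(\delta_0\log g)$ SoS relaxation of maximum clique on $G_{g,1/2}$ has value at least $g^{1/4}$.*

Jones, Potechin, Rajendran, Tulsiani and Xu [JPR+21] extended such bounds to sparse graphs. Their final open problem points to the question behind the degree bounds: do certificates for independent set have to be *large*? For dense graphs, degree gives little information about this. The known trade-offs between size and width or degree [BW01, AH19] start to apply at about the square root of the number of variables, while here the relevant degree is logarithmic.

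The size question has been difficult even for resolution. It was raised in [BGLR12, BGL13], and the published lower bounds for $G_{n,1/2}$ all restrict the proofs or change the encoding. In this paper we prove a superpolynomial lower bound for general resolution. It holds far above the true clique number, in the regime of the planted clique problem.

### 1.1 Our main results

**Definition 1.3** (Clique formula). For a graph $G=(V,E)$, the formula $\mathrm{Clique}(G,k)$ has variables $x_{i,v}$ for *positions* $i\in[k]$ and vertices $v\in V$. Its clauses are:

- $\bigvee_{v} x_{i,v}$ for each $i$;
- $\neg x_{i,v}\vee\neg x_{i,w}$ for each $i$ and $v\ne w$;
- $\neg x_{i,v}\vee\neg x_{j,w}$ for $i\neq j$ and $\{v,w\}\notin E$, including $v=w$.

Resolution derives $A\vee B$ from $A\vee x$ and $B\vee\neg x$. A refutation derives the empty clause, and its size is its number of clauses. Logarithms are base 2, and w.h.p. means with probability $1-o(1)$ as $n\to\infty$.

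**Theorem 1.4.** *Let $k=k(n)\ge4$ be such that*
$$L:=\frac{\log n}{\log k\cdot\log\log n}\ \ge\ 2^{15}.$$
*W.h.p. over $G\sim G_{n,1/2}$, every resolution refutation of $\mathrm{Clique}(G,k)$ has size greater than $n^{(\log L)/4000}$.*

**Remark 1.5.** The bound is superpolynomial whenever $k=n^{o(1/\log\log n)}$. For fixed $\varepsilon>0$ and $k\le2^{(\log n)^{1-\varepsilon}}$ it is $n^{\Omega(\varepsilon\log\log n)}$. Increasing $k$ only adds clauses, so it makes refutation easier and lower bounds stronger. We have not optimized the constants.

**Remark 1.6.** The theorem falls short of the expected truth in two ways. One expects size $n^{\Omega(\log n)}$, and one expects it for $k=n^{\Omega(1)}$. We prove neither.

The lower bound survives if the proof can call SoS as a subroutine. A vertex $v$ is *available* to position $i$ in a clause $C$ if placing $v$, and nothing else, at position $i$ satisfies no literal of $C$. Call $C$ a *degree-$D$ SoS axiom* if, for some $I\subseteq[k]$, the degree-$D$ SoS relaxation of maximum clique has value less than $|I|$ on the subgraph induced by the vertices available to positions in $I$. Every such clause follows from the formula. These axioms model pruning by the Lovász $\vartheta$ function and its strengthenings.

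**Theorem 1.7.** *There is an absolute constant $\delta>0$ such that Theorem 1.4 still holds when all degree-$(\delta\log n)$ SoS axioms are added to the formula.*

The only property of $G$ used for Theorem 1.4 is that small sets of vertices have the expected number of common neighbors. Explicit graphs have this property too.

**Theorem 1.8.** *For all sufficiently large primes $n\equiv1\pmod 4$, the bound of Theorem 1.4 holds for the Paley graph on $n$ vertices.*

### 1.2 Our approach

We view a refutation as a strategy for a prover who asks about the clique and may forget the answers [Pud00]. Our adversary holds a small clique of *commitments*. For every other position it keeps a large pool of candidates adjacent to all of them. When a pool becomes too small, the adversary commits to one of its vertices. It can hold only $O(\log n)$ commitments, so it must avoid every clause that would demand more.

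The first ingredient is to choose the meaning of "too small" at random, from a heavy-tailed distribution and separately for each position. This is a continuous version of the filter lemma that Razborov introduced for the weak pigeonhole principle [Raz01, Raz04]; see also [dRNRS20].

For clique, this idea by itself yields only a polynomial bound. The natural analysis loses a factor $2^{\Theta(\log n)}$ per commitment in two places, and most of the proof goes into reducing both losses to $\mathrm{polylog}(n)$. First, a random restriction leaves each clause with a *kernel* of $O(\log\log n)$ vertices, outside of which commitments barely affect its pools. Second, we use a potential in the style of Erdős and Selfridge [ES73], with each of its terms charged to the youngest commitment involved. This charging is what lets the prover forget arbitrary subsets of commitments at little cost to us.

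### 1.3 Related work

Beame, Impagliazzo and Sabharwal [BIS07] proved exponential resolution lower bounds for independent set in sparse random graphs, where the independence number is polynomially large. We use their device of assigning a block of vertices to each position. Pang [Pan21] proved a general resolution lower bound of $\exp(\Omega(k^{1-\varepsilon}))$ at edge density $n^{-\Theta(1/k)}$. At density $1/2$, where that result has $k=\Theta(\log n)$, it is not superpolynomial.

Bounds of $n^{\Omega(k)}$ near the threshold density are known for tree-like resolution [BGL13] and regular resolution [ABdR+21]. They are also known for the binary encoding [LPRT17], for which there are recent cutting planes lower bounds as well [dREGJR26]. A recent preprint of Atserias [Ats26] treats worst-case graphs by a reduction from 3-SAT.

Closest to our range of $k$ is the work of de Rezende, Potechin and Risse [dRPR23]. They prove a size bound of $n^{\Omega(\log n)}$ for $k=n^{\Omega(1)}$ in Sherali–Adams with polynomially bounded coefficients. Unary Sherali–Adams is incomparable with resolution, so their result does not apply here. Both [ABdR+21] and [dRPR23] use the fact that only a few vertices have atypical neighborhoods in a given large set. Lemma 4.1 below is a version of that fact.

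On the degree side, [JPR+21] was followed by SoS lower bounds for graphs of constant average degree [KPX24].

### 1.4 Organization of the paper

Section 2 sets up notation and reduces our theorems to one statement about dags of boxes. Section 3 outlines the proof of that statement. Kernels are constructed in Section 4, thresholds in Section 5, and the adversary in Section 6. Section 7 lists open problems.

## 2 Technical Preliminaries

Throughout, $n$ is sufficiently large and $k,L$ are as in Theorem 1.4, so $k\le n^{0.01}$. Set
$$m=\lfloor n/k\rfloor\ge n^{0.98},\qquad t=\Big\lfloor\frac{\log m}{1000}\Big\rfloor,\qquad s=\lceil\log\log n\rceil .$$
Then $s\le t$ and $2^t\le m^{0.001}$. Fix disjoint intervals $V_1,\dots,V_k\subseteq V=[n]$ of size $m$, which we call *blocks*. For $\gamma\subseteq V$, let $N_l(\gamma)$ be the set of vertices of $V_l$ adjacent to every vertex of $\gamma\setminus V_l$, and let $|\gamma|_l=|\gamma\setminus V_l|$.

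### 2.1 Pseudorandom graphs

**Definition 2.1.** $G$ is *pseudorandom* if, for every $l$ and every $\gamma\subseteq V\setminus V_l$ with $|\gamma|\le6t$,
$$\big|\,|N_l(\gamma)|-2^{-|\gamma|}m\,\big|\le m^{0.6}.$$

**Proposition 2.2.** *$G_{n,1/2}$ is pseudorandom w.h.p., and so is every sufficiently large Paley graph of prime order.*

*Proof.* In $G_{n,1/2}$, the quantity $|N_l(\gamma)|$ is binomial. By Hoeffding's inequality each condition fails with probability at most $2\exp(-2m^{0.2})$, and there are $\exp(O(\log^2n))$ conditions.

In the Paley graph, $|N_l(\gamma)|=2^{-|\gamma|}\sum_{x\in V_l}\prod_{v\in\gamma}(1+\chi(x-v))$, where $\chi$ is the quadratic character. For a nonconstant squarefree polynomial $f$, the sum of $\chi(f(x))$ over an interval is $O(\deg f\cdot\sqrt n\log n)$. This is a standard consequence of Weil's bound [MS97]. Expanding the product gives an error of $O(t\sqrt n\log n)\le m^{0.6}$. ∎

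### 2.2 Boxes

**Definition 2.3** (Box dag). A *box* is a tuple $Q=(U_1,\dots,U_k)$ of *sides* $U_l\subseteq V_l$. A *box dag* is a finite directed acyclic graph whose nodes are boxes and whose root is $(V_1,\dots,V_k)$. Each non-leaf $Q$ has children $Q',Q''$, possibly equal, and an index $l$ such that
$$U_l\subseteq U'_l\cup U''_l,\qquad U_j\subseteq U'_j\cap U''_j\quad\text{for all }j\ne l .$$

**Definition 2.4** (Open box). A box is *open* if there is a clique $u$ such that each $l\in[k]$ satisfies one of the following:

- $u$ has exactly one vertex in $V_l$, and that vertex lies in $U_l$;
- $u$ has no vertex in $V_l$, and $|U_l\cap N_l(u)|\ge m^{0.9}$.

Our main technical result is deterministic.

**Theorem 2.5.** *If $G$ is pseudorandom, then every box dag with at most $n^{(\log L)/4000}$ nodes has an open leaf.*

*Proof of Theorems 1.4 and 1.8, assuming Theorem 2.5.* Associate with a clause $C$ the box whose side $U_l$ consists of the vertices of $V_l$ available to position $l$. The empty clause gives $(V_1,\dots,V_k)$.

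Suppose $C$ is obtained by resolving on $x_{l,w}$. For $j\ne l$, every literal of position $j$ in a premise also occurs in $C$, so $U_j$ lies in the $j$-th side of both premises. Every $v\in U_l$ falsifies one of $x_{l,w}$ and $\neg x_{l,w}$, so it lies in the $l$-th side of one premise. A refutation therefore gives a box dag of no greater size, whose leaves are axioms.

The first two kinds of axioms have an empty side, so they are not open. For $\neg x_{i,v}\vee\neg x_{j,w}$ we have $U_i\subseteq\{v\}$ and $U_j\subseteq\{w\}$. If this box were open, $v$ and $w$ would be distinct vertices of the clique $u$, which contradicts $\{v,w\}\notin E$. So no leaf is open. Now apply Proposition 2.2 and Theorem 2.5. ∎

**Remark 2.6.** The same argument allows weakening, clauses that force the clique to be listed in increasing order, and extension variables that are arbitrary functions of a single position.

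### 2.3 Sum-of-Squares axioms

The degree-$D$ SoS relaxation of maximum clique maximizes $\widetilde{\mathbb E}[\sum_v x_v]$ over degree-$D$ pseudoexpectations satisfying $x_v^2=x_v$, and $x_vx_w=0$ for non-edges. Its value is at least the clique number. The value cannot decrease when vertices are added to the graph, since the new variables may be set to zero.

**Lemma 2.7.** *Let $\delta=\delta_0/5$. W.h.p. every induced subgraph of $G_{n,1/2}$ on at least $m^{0.9}$ vertices has degree-$(\delta\log n)$ SoS value at least $k$.*

*Proof.* Let $g=\lceil n^{0.2}\rceil$, and let $q\in[n^{0.6},2n^{0.6}]$ be prime. A fixed set $P$ with $|P|\ge m^{0.9}$ contains a subset that we may identify with $[g]\times\mathbb Z_q$. The $q^2$ sets $\{(i,a+bi):i\in[g]\}$ pairwise share at most one vertex, so they induce independent copies of $G_{g,1/2}$.

By Fact 1.2, each copy has value at least $g^{1/4}\ge k$ with probability at least $1/2$. Thus $P$ fails with probability at most $2^{-q^2}\le2^{-n^{1.2}}$. Take a union bound over the at most $2^n$ choices of $P$. ∎

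*Proof of Theorem 1.7, assuming Theorem 2.5.* It suffices to show that the box of an SoS axiom is not open. Suppose it is open with clique $u$, and let $I$ be the set of positions in the axiom. If $u$ meets every block indexed by $I$, the available vertices contain a clique of size $|I|$. Otherwise there are at least $m^{0.9}$ available vertices, and Lemma 2.7 applies. In both cases the SoS value is at least $|I|$, a contradiction. ∎

## 3 An overview of the proof techniques

We walk down from the root while keeping the current box open. If the block being split holds a commitment, we follow that vertex. Otherwise we follow the child that retains more of the pool. We commit in block $l$ when the relative density of its pool falls below a threshold $\tau_l$, and we drop commitments that are no longer needed. The danger is a node that requires $t$ commitments at once.

**Failure of a fixed threshold.** A random vertex from a pool of density $\tau$ lands in a given side of density $d$ with probability about $d/\tau$ at most. So we can hope to avoid a node with $t$ sides of density far below $\tau$. A node with $t$ sides just below $\tau$ is equally fatal, however, and committing gives no protection against it. Changing $\tau$ only moves this problem.

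**Heavy-tailed thresholds.** Draw each $\tau_l$ from a Pareto distribution with a small exponent $\theta$. Given that a side is below its threshold, it is within a factor $Z$ of the threshold with probability at most $\theta\ln Z$. This holds whatever the density of the side. To keep all $k$ thresholds below $1$, we need $\theta\approx\log k/\log n$. Each dangerous node then receives an expected weight of roughly $(\theta\ln Z)^t$. This is superpolynomially small if $\theta\ln Z=o(1)$, because $t=\Theta(\log n)$.

**Keeping $Z$ small.** The factor $Z$ is the total slack in our estimate $d/\tau$. We must avoid $Z=2^{\Omega(t)}$, which can arise in two ways.

First, each commitment can double the relative density of a side. Kernels ensure that at most $s$ commitments have this effect on any one box.

Second, the prover may keep any of $2^t$ subsets of our commitments, add more, and repeat for a superpolynomial number of rounds. A union bound over the subsets is too costly. A single potential that grows slightly with each commitment does not work either, since the growth can accumulate. We grade the potential by the number of commitments that a term uses, and bound the contribution of each vertex when it is chosen. Later deletions can only reduce that contribution. This costs a factor $O(t^2)$, and in total $Z\le\log^3n$.

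For the rest of the paper, fix a pseudorandom graph $G$ and a box dag with $S\le n^{(\log L)/4000}$ nodes. Since $\log L\le s$, we have $S\le m^{s/4}$.

## 4 Kernels

### 4.1 Exceptional vertices

**Lemma 4.1.** *For every $l$ and $U\subseteq V_l$, there is a set $H_l(U)$ of at most $m^{0.17}$ vertices with the following property. Every $\gamma\subseteq V\setminus(V_l\cup H_l(U))$ with $|\gamma|\le3t$ satisfies*
$$\big|\,|U\cap N_l(\gamma)|-2^{-|\gamma|}|U|\,\big|\le m^{0.92}.$$

*Proof.* Let $\gamma_1,\dots,\gamma_h$ be a maximal family of pairwise disjoint subsets of $V\setminus V_l$, each of size at most $3t$, that violate the inequality. Let $H_l(U)$ be their union. The empty set does not violate the inequality, so by maximality every violating set meets $H_l(U)$. It remains to bound $h$.

Let $f_i=1_{N_l(\gamma_i)}-2^{-|\gamma_i|}$, viewed as a vector in $\mathbb R^{V_l}$. Then $\|f_i\|^2\le m$. For $i\neq j$, applying pseudorandomness to $\gamma_i$, $\gamma_j$ and $\gamma_i\cup\gamma_j$ gives $|\langle f_i,f_j\rangle|\le3m^{0.6}$. For a suitable choice of signs,
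$$h\,m^{0.92}\le\Big\langle1_U,\sum_i\pm f_i\Big\rangle\le\sqrt m\,\sqrt{hm+3h^2m^{0.6}} .$$
Hence $h\le2m^{0.16}$, and $|H_l(U)|\le3th\le m^{0.17}$. ∎

Fix one such set $H_l(U)$ for every $l$ and $U$.

### 4.2 Restricting the commitments

All commitments will come from a sparse set $W\subseteq V$. We measure the density of a side $U\subseteq V_l$ relative to a set $\gamma$ by
$$d_l(U,\gamma):=\frac{2^{|\gamma|_l}\,|U\cap N_l(\gamma)\cap W|}{\sqrt m}.$$
This quantity is monotone and subadditive in $U$. Let $\xi=m^{-0.07}$.

**Lemma 4.2** (Kernels). *There is a set $W\subseteq V$, and for each node $Q$ a set $K(Q)\subseteq W$ with $|K(Q)|<s$, such that the following holds. For every node $Q=(U_1,\dots,U_k)$, every $l$, and every $\gamma\subseteq W$ with $|\gamma|\le3t$:*

1. $\big|\,d_l(U_l,\gamma)-2^{|\gamma|_l}|U_l\cap N_l(\gamma)|/m\,\big|\le\xi/3$;
2. $\big|\,d_l(U_l,\gamma)-d_l(U_l,\gamma\cap K(Q))\,\big|\le\xi$.

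*Proof.* Put each vertex in $W$ independently with probability $m^{-1/2}$.

Consider the sets $A=U_l\cap N_l(\gamma)$, over all nodes, all $l$, and all $\gamma\subseteq V$ with $|\gamma|\le3t$. There are $\exp(O(\log^2n))$ of them. By Bernstein's inequality, each satisfies $\big||A\cap W|-|A|/\sqrt m\big|\le m^{0.4}$ except with probability $2\exp(-m^{0.3}/4)$. Since $2^{3t}m^{-0.1}\le\xi/3$, part 1 holds w.h.p.

To construct $K(Q)$, start from $K=\emptyset$. As long as there are $\beta\subseteq K$ and $l\in[k]$ such that $H_l(U_l\cap N_l(\beta))$ contains a vertex of $W\setminus K$, add one such vertex to $K$.

If $K$ reaches size $s$, then $W$ contains a sequence of $s$ distinct vertices of the following kind. Each vertex lies in a set that is determined by its predecessors, does not otherwise depend on $W$, and has size at most $2^skm^{0.17}\le m^{0.19}$. This has probability at most $(m^{0.19}m^{-0.5})^s$. As $S\le m^{s/4}$, w.h.p. every node has $|K(Q)|<s$. Fix a $W$ for which this and part 1 both hold.

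For part 2, let $\beta=\gamma\cap K(Q)$. By construction, $\gamma\setminus\beta$ avoids $H_l(U_l\cap N_l(\beta))$. Apply Lemma 4.1 to the set $U_l\cap N_l(\beta)$ and the vertices $\gamma\setminus(\beta\cup V_l)$. This gives
$$\Big|\,2^{|\gamma|_l}\frac{|U_l\cap N_l(\gamma)|}m-2^{|\beta|_l}\frac{|U_l\cap N_l(\beta)|}m\,\Big|\le2^{3t}m^{-0.08}\le\xi/3 .$$
Two applications of part 1 complete the proof. ∎

We fix $W$ and the kernels from now on.

**Corollary 4.3.** *Let $Q$ be a node, $\beta\subseteq K(Q)$, and $u\subseteq W$ with $|u|\le2t$. Then for every $l$,*
$$d_l(U_l,\beta\cup u)\le2^s\,d_l(U_l,\beta)+\xi .$$

*Proof.* Let $\beta'=(\beta\cup u)\cap K(Q)$. Since $\beta\subseteq\beta'$ and $|\beta'|<s$, the definition of $d_l$ gives $d_l(U_l,\beta')\le2^sd_l(U_l,\beta)$. Now apply Lemma 4.2(2) with $\gamma=\beta\cup u$. ∎

## 5 Thresholds

Set
$$\tau_0=m^{-0.05},\qquad Z=2^{s+6}t^2 .$$
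For large $n$ we have $\xi\le\tau_0/100$ and $Z\le\log^3n$.

**Definition 5.1** (Dangerous pairs). Let thresholds $\tau_1,\dots,\tau_k>\tau_0$ be given. For a pair $o=(Q,\beta)$, where $Q$ is a node and $\beta\subseteq K(Q)$, define
$$J(o)=\{l:d_l(U_l,\beta)<\tau_l\},\qquad\kappa(o,l)=\frac{Z\max\{d_l(U_l,\beta),\tau_0\}}{\tau_l},$$
$$T(o)=\{l:\kappa(o,l)<1\}.$$
The pair $o$ is *dangerous* if $|J(o)|\ge t$. Its *weight* is $\prod_{l\in T(o)}\kappa(o,l)$.

Thus $J(o)$ is the set of blocks in which we must be committed. The set $T(o)\subseteq J(o)$ consists of the blocks that are far enough below their thresholds to offer protection.

**Lemma 5.2.** *There are thresholds $\tau_1,\dots,\tau_k\in(\tau_0,1/2]$ for which the total weight of the dangerous pairs is less than $1$.*

*Proof.* Let $\theta=50\log k/\log m$. Choose the $\tau_l$ independently, with
$$\Pr[\tau_l>x]=(\tau_0/x)^\theta\qquad\text{for }x\ge\tau_0 .$$
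Then $\Pr[\tau_l>1/2]\le m^{-0.04\theta}=k^{-2}$. So all thresholds are at most $1/2$ with probability at least $3/4$.

Fix a pair $o$ and an index $l$, and write $d=\max\{d_l(U_l,\beta),\tau_0\}$. Almost surely, $l\in J(o)$ exactly when $\tau_l>d$. Conditioned on this event, $X=\tau_l/d$ satisfies $\Pr[X>x]=x^{-\theta}$ for $x\ge1$. Therefore
$$\mathbb E\big[\min\{1,\kappa(o,l)\}\ \big|\ l\in J(o)\big]=\mathbb E\big[\min\{1,Z/X\}\big]=1-Z^{-\theta}+\frac{\theta Z^{-\theta}}{1+\theta}\le\theta(1+\ln Z)=:\eta .$$
We have $\theta\le52\log k/\log n$ and $1+\ln Z\le3\log\log n$. Hence $\eta\le156/L\le L^{-1/2}<1$.

The weight of $o$ equals $\prod_{l\in J(o)}\min\{1,\kappa(o,l)\}$. By independence of the thresholds,
$$
\begin{aligned}
\mathbb E\Big[1_{|J(o)|\ge t}\prod_{l\in J(o)}\min\{1,\kappa(o,l)\}\Big]
&\le\eta^t\,\mathbb E\prod_{l\in J(o)}\frac{\min\{1,\kappa(o,l)\}}{\eta}\\
&\le\eta^t\prod_{l=1}^k\big(\Pr[l\notin J(o)]+\Pr[l\in J(o)]\big)=\eta^t .
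\end{aligned}
$$
There are at most $2^sS$ pairs, and $t\ge(\log n)/1100$. So the expected total weight of the dangerous pairs is at most
$$2\log n\cdot n^{(\log L)/4000}\cdot n^{-(\log L)/2200}=o(1).$$
Markov's inequality completes the proof. ∎

We fix such thresholds from now on.

## 6 The adversary

### 6.1 A potential that survives forgetting

Let $u$ be a set of vertices, $o=(Q,\beta)$ a dangerous pair, and $I\subseteq T(o)$. We say that $u$ *hits* $(o,I)$ if, for every $l\in I$, it contains a vertex of
$$R(o,l):=U_l\cap N_l(\beta).$$
For $0\le i\le2t$, define
$$\Phi_i(u)=\sum_{o\text{ dangerous}}\ \ \sum_{\substack{I\subseteq T(o),\ |I|=i\\u\text{ hits }(o,I)}}\ \ \prod_{l\in T(o)\setminus I}\kappa(o,l).$$
Here $\Phi_0$ is the total weight, which is less than $1$. For $i\ge1$ we have $\Phi_i(\emptyset)=0$.

**Definition 6.1** (Safe sequence). A sequence $(v_1,\dots,v_a)$ of $a\le2t$ vertices of $W$, lying in distinct blocks, is *safe* if
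$$\Phi_i(\{v_1,\dots,v_b\})-\Phi_i(\{v_1,\dots,v_{b-1}\})<\frac1{2t}$$
for all $1\le b\le a$ and $1\le i\le2t$.

We also write $u$ for the set of entries of a sequence $u$.

**Lemma 6.2.** *Let $u$ be a safe sequence.*

1. *Every subsequence of $u$ is safe.*
2. *There is no dangerous pair $o$ such that $u$ hits $(o,T(o))$.*
3. *Suppose that $|u|<2t$ and $u\cap V_l=\emptyset$. If $P\subseteq N_l(u)\cap W$ and $|P|\ge2^{-|u|}\sqrt m\,\tau_l/4$, then $(u,v)$ is safe for some $v\in P$.*

*Proof.* Suppose a set $u'$ misses $V_l$, and let $v\in V_l$. For $i\ge1$,
$$\Phi_i(u'\cup\{v\})-\Phi_i(u')=\sum_{o\text{ dangerous}}\ \sum_{\substack{l\in I\subseteq T(o),\ |I|=i\\u'\text{ hits }(o,I\setminus\{l\})}}1_{v\in R(o,l)}\prod_{j\in T(o)\setminus I}\kappa(o,j).\tag{6.1}$$
The right side can only decrease when vertices are deleted from $u'$. This proves part 1.

Summing the at most $2t$ increments along $u$ shows that $\Phi_i(u)<1$ for $1\le i\le2t$. The same holds for $i=0$. If $u$ hit $(o,T(o))$, we would have $|T(o)|\le|u|\le2t$, and the term $I=T(o)$ would contribute $1$ to $\Phi_{|T(o)|}(u)$. This proves part 2.

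For part 3, choose $v\in P$ uniformly at random, and let $o=(Q,\beta)$ be dangerous. We have $P\cap R(o,l)\subseteq U_l\cap N_l(\beta\cup u)\cap W$ and $|u|\le|\beta\cup u|_l$. By Corollary 4.3,
$$\Pr[v\in R(o,l)]\le\frac{4\,d_l(U_l,\beta\cup u)}{\tau_l}\le\frac{4\,(2^sd_l(U_l,\beta)+\xi)}{\tau_l}\le\frac{\kappa(o,l)}{8t^2}.$$
Substitute this into (6.1) with $u'=u$. Each term is then bounded by $1/(8t^2)$ times the term $(o,I\setminus\{l\})$ of $\Phi_{i-1}(u)$. Hence
$$\mathbb E_v\big[\Phi_i(u\cup\{v\})-\Phi_i(u)\big]\le\frac{\Phi_{i-1}(u)}{8t^2}<\frac1{8t^2}.$$
By Markov's inequality, the increment of $\Phi_i$ reaches $1/(2t)$ with probability at most $1/(4t)$. There are $2t$ values of $i$, so at least half of the vertices $v\in P$ make $(u,v)$ safe. ∎

### 6.2 Moving to a child

**Definition 6.3** (Witness). A *witness* for a node $Q=(U_1,\dots,U_k)$ is a safe sequence $u$ such that:

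- **(W1)** $u$ is a clique, and $u\cap V_l\subseteq U_l$ for every $l$;
- **(W2)** $d_l(U_l,u\cap K(Q))\ge\tau_l$ whenever $u\cap V_l=\emptyset$.

**Lemma 6.4.** *If a non-leaf node has a witness, then one of its children has a witness.*

*Proof.* Let $u$ be a witness for $Q$, and let $l$ be the index from Definition 2.3. Call $j$ *free* if this initial $u$ has no vertex in $V_j$. By (W2) and Lemma 4.2(2), every free $j$ satisfies $d_j(U_j,u)\ge\tau_j-\xi$.

*Step 1: choosing the child.* If $l$ is not free, choose a child whose $l$-th side contains the vertex of $u$ in $V_l$. If $l$ is free, use subadditivity to choose a child whose $l$-th side $U'_l$ satisfies $d_l(U'_l,u)\ge d_l(U_l,u)/2$. Call the chosen child $Q'$.

In every other block, the side of $Q'$ contains the side of $Q$. So (W1) holds for $Q'$. Let $\beta=u\cap K(Q')$ and $o=(Q',\beta)$. Applying Lemma 4.2(2) to $Q'$ gives
$$d_j(U'_j,\beta)\ge\frac{\tau_j-\xi}2-\xi\ge\frac{\tau_j}3\qquad\text{for every free }j.\tag{6.2}$$

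*Step 2: the pair $o$ is not dangerous.* Every $j\in T(o)$ has $d_j(U'_j,\beta)<\tau_j/Z<\tau_j/3$, so by (6.2) it is not free. The vertex of $u$ in $V_j$ lies in $U'_j$. It also lies in $N_j(\beta)$, because $u$ is a clique containing $\beta$. Thus $u$ contains a vertex of $U'_j\cap N_j(\beta)$ for every $j\in T(o)$. By Lemma 6.2(2), $o$ cannot be dangerous. In other words, $|J(o)|<t$.

*Step 3: forgetting.* Delete every vertex of $u$ that is neither in $\beta$ nor in a block indexed by $J(o)$. By Lemma 6.2(1), the remaining sequence $u'$ is safe. It satisfies (W1) for $Q'$, and $u'\cap K(Q')=\beta$. Every block indexed by $J(o)$ that $u'$ misses is free.

*Step 4: committing.* We extend $u'$ into these blocks one at a time, maintaining $u'\cap K(Q')=\beta$. Throughout, $|u'|\le|\beta|+|J(o)|<2t$. For the next such block $j$, let
$$P=\big(U'_j\cap N_j(u')\cap W\big)\setminus K(Q').$$
By (6.2) and Lemma 4.2(2),
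$$|P|\ge2^{-|u'|}\sqrt m\,\Big(\frac{\tau_j}3-\xi\Big)-s\ge2^{-|u'|}\sqrt m\,\frac{\tau_j}4 .$$
The last inequality uses $\xi\le\tau_j/100$ and $2^{-2t}\sqrt m\,\tau_0\ge m^{0.4}$. Lemma 6.2(3) provides a vertex $v\in P$ such that $(u',v)$ is safe. Appending $v$ preserves (W1) and leaves $u'\cap K(Q')$ unchanged.

At the end, $u'$ meets every block indexed by $J(o)$. Any block $V_j$ that it misses therefore has $d_j(U'_j,\beta)\ge\tau_j$, which is (W2) for $Q'$. ∎

### 6.3 Proof of Theorem 2.5

The empty sequence is a witness for the root, since Lemma 4.2(1) gives $d_l(V_l,\emptyset)\ge1-\xi/3\ge\tau_l$. The dag is finite and acyclic, so Lemma 6.4 leads to a leaf $Q$ with a witness $u$.

In every block that $u$ meets, its vertex lies in the corresponding side, by (W1). In every block $V_l$ that $u$ misses, (W2) and both parts of Lemma 4.2 give
$$|U_l\cap N_l(u)|\ge2^{-2t}m\,(\tau_0-2\xi)\ge m^{0.9}.$$
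Hence $Q$ is open. This proves Theorem 2.5, and with it Theorems 1.4, 1.7 and 1.8. ∎

## 7 Open Problems

The most immediate problem is to reach $k=n^{\Omega(1)}$ and size $n^{\Omega(\log n)}$. Both limitations arise in Lemma 5.2. Our adversary can hold $O(\log n)$ commitments, and each one gains only the factor $L^{\Omega(1)}$ coming from the uncertainty in its threshold. A polynomial gain per commitment seems to need a different mechanism.

Theorem 1.7 allows SoS certificates only as axioms. We do not obtain a lower bound on the number of monomials in an SoS refutation of unrestricted degree with negated variables. In a static proof, monomials can cancel, and following a single path no longer suffices.

Finally, one would like to replace pseudorandomness by the Ramsey property alone. In a general Ramsey graph, every commitment may change the density of a side by a constant factor, so small kernels need not exist.
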